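\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks=false]{hyperref}

\title[The threshold of blowup for the cubic wave equation]{The threshold between dispersion and blowup\\ for the focusing cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\BB{\mathbb{B}}
\def\Sp{\mathbb{S}}
\def\cH{\mathcal{H}}
\def\Hr{\mathcal{H}_{\mathrm{rad}}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cU{\mathcal{U}}
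\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\bS{\mathbf{S}}
\def\bU{\mathbf{U}}
\def\bG{\mathbf{G}}
\def\bP{\mathbf{P}}
\def\bQ{\mathbf{Q}}
\def\bR{\mathbf{R}}
\def\bA{\mathbf{A}}
\def\bI{\mathbf{I}}
\def\wP{\widetilde{\mathbf{P}}}
\def\rg{\operatorname{rg}}
\def\eps{\varepsilon}

\begin{document}

\begin{abstract}
For the focusing cubic wave equation in three space dimensions, Burtscher and Donninger constructed a local codimension-1 Lipschitz manifold of hyperboloidal data whose solutions approach Lorentz boosts of $\sqrt2/t$. We show that this behavior is generic on the entire threshold of blowup. For data of any size and without symmetry, dispersion and blowup occur on open sets with a common boundary. All solutions on this boundary are global, and those which converge to a boost of $\pm\sqrt2/t$ form a real-analytic hypersurface that is open and dense in it. We also find the optimal rate of convergence, show that every radial threshold solution is asymptotically selfsimilar, and transfer the results to the Cauchy problem. This proves the threshold conjecture of Bizo\'n and Zengino\u{g}lu for generic threshold data. The main step is to show that ODE blowup takes place on an open dense subset of every blowup surface.
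\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper is about real-valued solutions of the focusing cubic wave equation
\begin{equation}\label{cwe}
 \Box v+v^3=0,\qquad \Box=-\partial_t^2+\Delta_x,\qquad x\in\RR^3 .
\end{equation}
Small solutions disperse, while large ones may blow up in finite time. The solution $v_0(t,x)=\sqrt2/t$ does neither for $t\geq1$. On the basis of numerical experiments with radial data, Bizo\'n and Zengino\u{g}lu \cite[Conjecture 3]{BZ} predicted that the borderline between the two regimes has codimension one and consists of global solutions asymptotic to $\pm v_0$.

The rigorous evidence so far is local, or concerns special solutions. Donninger and Zengino\u{g}lu \cite{DZ} proved that $v_0$ is stable along a manifold of codimension four. Burtscher and Donninger \cite{BD} lowered the codimension to one by allowing for Lorentz boosts. Duyckaerts and Negro \cite{DN} found a two-parameter family of solutions, governed by an ordinary differential equation, within which the threshold solutions are indeed asymptotic to $\pm v_0$. Our purpose is to prove the prediction for generic threshold data, with no restriction on size or symmetry.

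As in \cite{BZ,DZ,BD}, conformal invariance turns the question into one about blowup. We first state a theorem on arbitrary blowup solutions, and then our main Theorem~\ref{main} on the threshold.

\subsection*{The blowup result}
In the blowup picture we call the unknown $u$ and the coordinates $z=(T,X)$. Data in $H^1_{\rm loc}\times L^2_{\rm loc}(\RR^3)$ at $T=-1$ determine a solution of $\Box u+u^3=0$ on a maximal domain
\[
 \Omega=\{(T,X): -1\le T<h(X)\},
\]
where either $h\equiv\infty$ or $h$ is $1$-Lipschitz (see Section~\ref{ssec:dev}). In the second case the graph $\Gamma$ of $h$ is the \emph{blowup surface}. The model solutions are $u_0=\sqrt2/(-T)$ and its Lorentz boosts
\[
 u_a(T,X)=\frac{\sqrt2}{-\langle a\rangle T-a\cdot X},\qquad a\in\RR^3,\quad \langle a\rangle=\sqrt{1+|a|^2}.
\]
For $T<0$ we use the scale-invariant norm
\begin{equation}\label{norm}
 \|u\|_T^2:=|T|\int_{B_{|T|}}\big(|\partial_Tu|^2+|\nabla_Xu|^2+T^{-2}u^2\big)(T,X)\,dX,
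\end{equation}
in which $u_a$ has constant size. We call $q\in\Gamma$ an \emph{ODE point} if $\|u(q+\cdot)\mp u_a\|_T\to0$ as $T\to0-$, for some sign and some $a\in\RR^3$.

\begin{theorem}[Structure of the blowup surface]\label{blowup}
Let $u$ be any solution with data in $H^1_{\rm loc}\times L^2_{\rm loc}(\RR^3)$ and $h\not\equiv\infty$.
\begin{enumerate}
\item[(i)] $\Gamma$ contains no null segment, that is, $|h(X)-h(Y)|<|X-Y|$ for all $X\ne Y$.
\item[(ii)] The ODE points form an open and dense subset of $\Gamma$. Near each of them, $\Gamma$ is a spacelike hypersurface of class $C^1$.
\end{enumerate}
\end{theorem}

\begin{remark}
In one space dimension such a description is due to Merle and Zaag, see \cite{MZ12} and the references there. In higher dimensions they determined the blowup rate for the conformal power \cite{MZ05}. For subconformal powers they proved that the noncharacteristic points with ODE profile form an open set on which $\Gamma$ is $C^1$ \cite{MZ15}. Caffarelli and Friedman \cite{CF} obtained a $C^1$ surface under sign conditions on the data. For regular perturbations, ODE blowup is stable for all powers and dimensions, by Ostermann \cite{O} and Kadar and Li \cite{KL}. The essential new assertions in Theorem~\ref{blowup} are (i) and the density in (ii). Part (i) is false for the cubic equation in dimensions $d\ge5$, as the explicit solution in \cite{GS} shows.
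\end{remark}

\subsection*{The decay result}
The Kelvin transform
\[
 (T,X)=\frac{(-t,x)}{t^2-|x|^2},\qquad u(T,X)=(t^2-|x|^2)\,v(t,x),
\]
preserves equation \eqref{cwe} and the spacetime $L^4$-norm. The disc $\{T\}\times B_{|T|}$ corresponds to a hyperboloid $\Sigma_T$, and $u_a$ corresponds to
\[
 v_a(t,x)=\frac{\sqrt2}{\langle a\rangle t-a\cdot x}.
\]
We follow \cite{BD} and pose data on $\Sigma_{-1}$. The space $H^1(\Sigma_{-1})\times L^2(\Sigma_{-1})$ used there is, by definition, the space
\[
 \cH:=H^1(\BB)\times L^2(\BB),\qquad \BB:=B_1,
\]
of the data $f=(u,\partial_Tu)(-1,\cdot)$. We write $\|v\|_{\Sigma_T}:=\|u\|_T$. This is equivalent to the normalized energy norm $|T|^{1/2}(\|v\|_{H^1(\Sigma_T)}+\|\nabla_nv\|_{L^2(\Sigma_T)})$ of \cite{BD}. A solution is \emph{global} if it exists up to $\Sigma_T$ for every $T<0$. It is then defined on the future domain of dependence $D^+(\Sigma_{-1})$.

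\begin{definition}\label{sets}
We divide $\cH$ into three sets.
\begin{itemize}
\item $\cD$ (dispersion): $v$ is global and $v\in L^4(D^+(\Sigma_{-1}))$.
\item $\cN$ (nondispersive solutions): $v$ is global and $v\notin L^4(D^+(\Sigma_{-1}))$.
\item $\cB$ (blowup): $v$ is not global.
\end{itemize}
The set $\cM\subseteq\cN$ consists of all data for which $v$ is global and $\|v\mp v_a\|_{\Sigma_T}\to0$ as $T\to0-$, for some sign and some $a\in\RR^3$.
\end{definition}

\begin{theorem}[Slow decay is the generic threshold behavior]\label{main}
\mbox{}
\begin{enumerate}
\item[(i)] The sets $\cD$ and $\cB$ are open in $\cH$, and $\partial\cD=\partial\cB=\cN$.
\item[(ii)] $\cM$ is a real-analytic hypersurface which separates dispersion from blowup. That is, near each point of $\cM$ there is a real-analytic function $F$ with $dF\neq0$ such that, locally,
\[
 \cD=\{F<0\},\qquad \cM=\{F=0\},\qquad \cB=\{F>0\}.
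\]
\item[(iii)] $\cM$ is open and dense in $\cN$. Moreover, the curves which avoid $\cN\setminus\cM$ form an open and dense subset of $C([0,1],\cH)$.
\item[(iv)] For all data in $\cM$ and all $\delta\in(0,1)$,
\[
 \|v\mp v_a\|_{\Sigma_T}=o(|T|^{\frac12}),\qquad
 \|v\mp v_a\|_{L^4(t,2t)L^4(B_{(1-\delta)t})}=o(t^{-\frac12})
\]
as $T\to0-$ and $t\to\infty$, respectively. The first rate is optimal: for every positive function $\eta$ with $\eta(T)\to0$, there are data in $\cM$, arbitrarily close to those of $v_0$ and with limit $v_0$, for which $\|v-v_0\|_{\Sigma_T}$ is not $O(\eta(T)|T|^{1/2})$.
\end{enumerate}
\end{theorem}

\begin{remark}
The main theorem of \cite{BD} provides a Lipschitz hypersurface inside $\cM$ near the data of $v_0$, with the rates $|T|^{\frac12-}$ and $t^{-\frac12+}$. It makes no assertion about data off this hypersurface. By (i) and (iii), a generic one-parameter family which joins dispersion to blowup meets the threshold, and does so only at solutions converging to some $\pm v_a$.
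\end{remark}

\begin{remark}
Genericity cannot be dropped. The smooth nonconstant selfsimilar profiles of Bizo\'n, Breitenlohner, Maison and Wasserman \cite{BBMW} give radial data in $\cN\setminus\cM$, and by (i) these data lie on the threshold.
\end{remark}

The conjecture in \cite{BZ} is formulated for radial solutions and includes a rate of convergence. Density in the subspace $\Hr$ of radial data does not follow from Theorem~\ref{main}, and we prove it separately.

\begin{theorem}[Radial threshold solutions]\label{radial}
\mbox{}
\begin{enumerate}
\item[(i)] For all data in $\cN\cap\Hr$ there is a nonzero selfsimilar solution $v_*=t^{-1}\psi_*(|x|/t)$ such that $\|v-v_*\|_{\Sigma_T}\to0$.
\item[(ii)] Parts {\rm(i)--(iii)} of Theorem~\ref{main} hold with $\Hr$ in place of $\cH$.
\item[(iii)] If $f\in\cM\cap\Hr$ belongs to $H^4(\BB)\times H^3(\BB)$, then there is $b\in\RR$ such that, for every $\delta\in(0,1)$,
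\[
 v(t,x)=\pm\frac{\sqrt2}{t+b}+O(t^{-4})\qquad\text{as } t\to\infty,\quad |x|\le(1-\delta)t .
\]
\end{enumerate}
\end{theorem}

Finally we turn to data on $\{t=0\}$ with finite conformal energy. Let $\cH_c$ be the completion of $C_c^\infty(\RR^3)^2$ in the norm $\|\langle x\rangle\nabla f_1\|_{L^2}+\|\langle x\rangle f_2\|_{L^2}$. Define $\cD,\cN,\cB,\cM\subseteq\cH_c$ as above, with $\{t\ge0\}$ in place of $D^+(\Sigma_{-1})$.

\begin{corollary}[Cauchy problem]\label{cauchy}
Parts {\rm(i)--(iii)} of Theorem~\ref{main} and the two decay estimates in {\rm(iv)} hold in $\cH_c$. Theorem~\ref{radial} holds for radial data in $\cH_c$, where in its part {\rm(iii)} the data are taken smooth and compactly supported. Smooth compactly supported data are dense in $\cM$, also within the radial class.
\end{corollary}

\subsection*{Additional remarks}
Duyckaerts and Negro \cite[Conjectures 1 and 2]{DN} conjectured that global nonscattering solutions are asymptotically selfsimilar, and that those asymptotic to $v_0$ form a hypersurface between scattering and blowup. Corollary~\ref{cauchy} gives a version of the second statement, with boosts allowed, and of the first for radial data. Their data space is larger and their notion of convergence is different. We do not treat data of critical regularity $\dot H^{1/2}\times\dot H^{-1/2}$, and we do not determine the asymptotics of nonradial solutions in the exceptional set $\cN\setminus\cM$. For the radial quintic equation near its ground state, an analogue of Theorem~\ref{main}(ii) was proved in \cite{KNS}.

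\subsection*{Outline}
Section~\ref{sec:prelim} contains the local theory and the monotonicity formula of Antonini--Merle and Merle--Zaag \cite{AM,MZ05}, whose dissipation is a flux through the light cone. In Section~\ref{sec:lin} we solve the equation linearized at $u_0$ explicitly. This gives a short construction of $\cM$ in Section~\ref{sec:local}. Like \cite{DZ,BD} it uses the Lyapunov--Perron method, but it needs no modulation equation.

The core of the paper is Section~\ref{sec:surface}, where we use the flux through all light cones at once. It first prevents concentration on the mantle of a cone, which gives Theorem~\ref{blowup}(i). We then rescale at points of $\Gamma$ where the limit of the monotone quantity is almost minimal. The rescaled solutions converge to one with vanishing flux along all null rays. Its reciprocal is affine on these rays, and this identifies it.

Moving the vertex of a cone along $\Gamma$ amounts to a small change of the data within $\cN$. In Section~\ref{sec:threshold} this turns the density of ODE points into the density of $\cM$. That section also treats radial data and the Cauchy problem.

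\subsection*{Notation}
The ball of radius $r$ about $0\in\RR^3$ is $B_r$. We write $p=(T_p,X_p)$, $e_0=(1,0)$, $R=|X|$, $\partial=(\partial_T,\nabla_X)$ and $u[T]=(u,\partial_Tu)(T,\cdot)$. For $\omega\in\Sp^2$ we put $\ell=(1,\omega)$ and $\ell\cdot\partial=\partial_T+\omega\cdot\nabla_X$. Backward cones are denoted by
\[
 J(p):=\{z:|X-X_p|\le T_p-T\},\qquad C(p):=J(p)\cap\{T\ge-1\}.
\]
In $L^qL^r$ the first exponent refers to time. The norm of $\cH$ is $\|\cdot\|$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The maximal development}\label{ssec:dev}
Let $u_{\rm lin}$ be the free wave with data $f$ at $T=-1$, and let $\bG g$ solve $-\Box\bG g=g$ with zero data. On bounded time intervals we have the energy and Strichartz estimates \cite[Corollary 1.3]{KT}
\begin{align}
 \sup_T\|w[T]\|_{H^1\times L^2}+\|w\|_{L^4L^{12}}&\lesssim\|f\|_{H^1\times L^2}+\|g\|_{L^1L^2},\qquad w=u_{\rm lin}+\bG g,\label{energy}\\
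 \|\bG g\|_{L^3L^6}&\lesssim\|g\|_{L^{6/5}L^{3/2}}.\label{strichartz}
\end{align}
Let $K\subseteq\{T\geq-1\}$ be compact, with $C(p)\subseteq K$ for all $p\in K$. A \emph{solution on $K$} is a function $u\in L^6(K)$ which agrees on $K$ with
\[
 \tilde u:=u_{\rm lin}+\bG(1_Ku^3).
\]
Only the data on the base of $K$ matter, so we may cut them off or extend them as convenient.

We recall the standard consequences of \eqref{energy}, the embedding $H^1\subseteq L^6$ and Gronwall's inequality. Solutions are unique, and they exist for a short time. The data which have a solution on $K$ form an open set. On this set $u$ depends analytically on $f$, by the implicit function theorem. A solution on $C(p)$ extends to $C(p+\eps e_0)$ for small $\eps$, because $\tilde u$ solves the equation there up to an error that tends to zero in $L^1L^2$. Hence
\[
 \Omega:=\{p:\text{there is a solution on }C(p)\}
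\]
has the form stated in the introduction.

Approximating $f$ and $1_Ku^3\in L^2$ by smooth functions gives smooth approximations of $\tilde u$. By the linear energy identity, they converge in the energy norm on compact spacelike hypersurfaces. They also converge in $H^1$ on light cones away from the vertex, locally uniformly in the vertex. This justifies the integral identities and inequalities below. It also shows that the notion of solution is invariant under Lorentz transformations and local conformal maps.

\subsection{The equation in similarity coordinates}
For $-1\le T<T_p$ and $r=T_p-T$, the rescaled data on a cross-section of $C(p)$ are
\[
 f^{p,T}(\xi):=(ru,r^2\partial_Tu)(T,X_p+r\xi),\quad\xi\in\BB,\qquad f^p:=f^{p,-1}.
\]
The element $f^p\in\cH$ is defined whenever $T_p>-1$, and it is jointly continuous in $p$ and in the data. For $p=0$ we write $\Psi(\tau)=(\psi,\psi_2)(\tau):=f^{0,T}$ with $T=-e^{-\tau}$. Then $\|\Psi(\tau)\|=\|u\|_T$, $\psi=tv$, and $u^4\,dz=\psi^4\,d\xi\,d\tau$. The equation becomes
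\begin{equation}\label{psi}
 \psi_{\tau\tau}+3\psi_\tau+2\xi\cdot\nabla\psi_\tau-\operatorname{div}\big(\nabla\psi-(\xi\cdot\nabla\psi)\xi\big)+2\psi=\psi^3,
\end{equation}
and $\psi_2=\psi_\tau+\xi\cdot\nabla\psi+\psi$. The solutions $u_a$ become static solutions $\Psi_a$, with first component $\psi_a$ and $\Psi_0=(\sqrt2,\sqrt2)$. By the inequalities of H\"older and Sobolev,
\begin{equation}\label{subcrit}
 \|w\|_T\lesssim|T|^{\frac12}\|w[T]\|_{H^1\times L^2(\RR^3)} .
\end{equation}
Thus the free evolution is a semigroup $\bS$ on $\cH$ with $\|\bS(\tau)\|\lesssim e^{-\tau/2}$. Our solutions are the Duhamel solutions of \cite{BD}, that is,
\begin{equation}\label{duhamel}
 \Psi(\tau)=\bS(\tau)f+\int_0^\tau\bS(\tau-\sigma)\big(0,\psi(\sigma)^3\big)\,d\sigma .
\end{equation}

\begin{lemma}[Continuation]\label{cont}
Let $f\in\cH$, $T_1\in(-1,0]$ and $K=C(0)\cap\{T\le T_1\}$. Suppose that the solution exists on $K\cap\{T\le T'\}$ for all $T'<T_1$, and that $m:=\int_Ku^4<\infty$. Then it exists on $K$, and with an absolute constant $C$,
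\[
 \|u\|_T\le C|T|^{\frac12}\big(\|f\|+e^{Cm}\|f\|^3\big),\qquad -1\le T\le T_1,\quad T\neq0 .
\]
\end{lemma}

\begin{proof}
Cut $K\cap\{T\le T'\}$ into $O(1+m)$ time slabs, on each of which $\|u\|_{L^4}$ is below a small absolute constant. Let $A_j$ be the $L^3L^6$-norm of $u$ on the $j$-th slab. Since $\|u^3\|_{L^{6/5}L^{3/2}}\le\|u\|_{L^4}^2\|u\|_{L^3L^6}$, estimate \eqref{strichartz} gives $A_j\le C\|f\|+\frac12\sum_{i\le j}A_i$. Hence $\sum_jA_j\le Ce^{Cm}\|f\|$, uniformly in $T'$. This bounds $1_Ku^3$ in $L^1L^2$, and \eqref{energy} and \eqref{subcrit} finish the proof.
\end{proof}

In particular, $f\in\cD$ if and only if there is a solution on $C(0)$. So $\cD$ is open and contains a ball $\{\|f\|<\eps_0\}$.

Next we change the slice. Let $L=\mu\Lambda$, where $\Lambda$ is a Lorentz transformation preserving the time orientation, and $\mu>0$ is so small that $LC(0)\subseteq\{T>-1\}$. Let $K_L$ be the closure of $C(0)\setminus LC(0)$. On the open set of those $f\in\cH$ which have a solution on $K_L$, define
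\[
 \bU_Lf:=(\mu\,\tilde u\circ L)[-1]\big|_{\BB}.
\]
For $L=e^{-\tau}\mathrm{Id}$ this is the flow $f\mapsto\Psi(\tau)$.

\begin{lemma}\label{slice}
The map $\bU_L$ is analytic and its derivative is surjective at every point. The data $f$ and $\bU_Lf$ belong to the same ones among the sets $\cD,\cN,\cB,\cM$. For $\Lambda=\mathrm{Id}$ all this also holds in $\Hr$.
\end{lemma}

\begin{proof}
The trace $\bU_Lf$ is a bounded linear function of $(f,1_{K_L}u^3)$, so it is analytic in $f$. To prove surjectivity, take any data on the base of $LC(0)$ and extend them to the hyperplane containing it. Solve $\Box\phi+3\cdot1_{K_L}u^2\phi=0$ backwards from this hyperplane. This is possible in the energy class, because the potential is in $L^\infty L^3$ in every frame. The derivative of $\bU_L$ maps $\phi[-1]|_\BB$ to the given data. If $\Lambda=\mathrm{Id}$, the construction can be done radially.

If $\Psi$ is the solution with data $f$, then $\tau\mapsto\bU_L\Psi(\tau)$ is the solution with data $\bU_Lf$. Existence up to the vertex and finiteness of the $L^4$-norm do not depend on the frame. Since $\bU_L$ is continuous and permutes the $\pm\Psi_a$, it maps $\cM$ into $\cM$. The converse follows because $\bU_{\mu'\Lambda^{-1}}\bU_L$ is a flow map for small $\mu'$.
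\end{proof}

\subsection{The flux through a light cone}
Define a continuous functional on $\cH$ by
\[
 E(\Psi):=\int_\BB\Big(\tfrac12\psi_\tau^2+\tfrac12\big(|\nabla\psi|^2-(\xi\cdot\nabla\psi)^2\big)+\psi^2-\tfrac14\psi^4\Big)d\xi,
\]
where $\psi_\tau$ stands for $\psi_2-\xi\cdot\nabla\psi-\psi$. This is the Lyapunov functional of \cite{AM,MZ05}. For a Borel set $A\subseteq\RR^{1+3}$ let
\[
 \cF(p;A):=\int_{\Sp^2}\int_0^\infty1_A(p-r\ell)\,\big|\partial_r\big(r\,u(p-r\ell)\big)\big|^2\,r\,dr\,d\omega .
\]
At $z=p-r\ell$ the derivative in the integrand equals $u-r\,\ell\cdot\partial u=u+(z-p)^\mu\partial_\mu u$. Moreover, $r\,dr\,d\omega$ is the Lorentz invariant measure on the cone. Hence $\cF$ is invariant under Poincar\'e transformations and under the scaling $u\mapsto\mu u(\mu\,\cdot)$.

\begin{lemma}\label{flux}
Let $-1\le T_1<T_2<T_p$. If the solution exists on $C(p)\cap\{T\le T_2\}$, then
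\begin{equation}\label{mono}
 E(f^{p,T_1})-E(f^{p,T_2})=\cF(p;\{T_1\le T\le T_2\}).
\end{equation}
If $p\in\Omega$, then
\begin{equation}\label{total}
 \cF(p;\{T\ge T_1\})=E(f^{p,T_1}).
\end{equation}
\end{lemma}

\begin{proof}
We may take $p=0$. Multiply \eqref{psi} by $\psi_\tau$ and use $3\psi_\tau^2+2\psi_\tau\,\xi\cdot\nabla\psi_\tau=\operatorname{div}(\xi\psi_\tau^2)$. The field $\nabla\psi-(\xi\cdot\nabla\psi)\xi$ is tangent to $\Sp^2$, so $\frac{d}{d\tau}E(\Psi)=-\int_{\Sp^2}\psi_\tau^2\,d\omega$. With $r=e^{-\tau}$ this is \eqref{mono}. If $p\in\Omega$, then $f^{p,T_2}\to0$ as $T_2\to T_p$ by \eqref{subcrit}, which gives \eqref{total}.
\end{proof}

For $T_1=-1$, the right side of \eqref{total} is a continuous function of $p$ computed from the initial data. The flux therefore stays bounded as $p\in\Omega$ approaches the blowup surface.

\section{The linearized evolution}\label{sec:lin}

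Linearization at $u_0$ gives
\begin{equation}\label{lin}
 \Box\phi+6T^{-2}\phi=0 .
\end{equation}
In similarity coordinates this defines a semigroup $\bS_0$ on $\cH$, whose generator is a bounded perturbation of that of $\bS$. The solutions $T^{-2}$ and $X^jT^{-2}$ show that $\mathbf q:=(1,2)$ and $\mathbf p_j:=(\xi^j,2\xi^j)$ satisfy $\bS_0(\tau)\mathbf q=e^\tau\mathbf q$ and $\bS_0(\tau)\mathbf p_j=\mathbf p_j$. With a loss of $e^{\eps\tau}$, the upper bound below is contained in \cite{DZ,BD}.

\begin{proposition}\label{linear}
There are bounded projections $\bQ,\bP,\wP$ on $\cH$ which add up to $\bI$, annihilate each other and commute with $\bS_0$, such that $\rg\bQ=\langle\mathbf q\rangle$ and $\rg\bP=\langle\mathbf p_1,\mathbf p_2,\mathbf p_3\rangle$. On $\cH_s:=\rg\wP$ we have
\[
 1\le e^{\tau/2}\big\|\bS_0(\tau)|_{\cH_s}\big\|\le C,\qquad \lim_{\tau\to\infty}e^{\tau/2}\bS_0(\tau)g=0\quad\text{for each }g\in\cH_s .
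\]
\end{proposition}

\begin{proof}
\textbf{Step 1. Reduction to a free wave.}
We use the classical Darboux operator
\[
 Z:=\partial_T^2-3T^{-1}\partial_T+3T^{-2},\qquad ZT^k=(k-1)(k-3)T^{k-2}.
\]
It satisfies $(\partial_T^2-6T^{-2})Z=Z\partial_T^2$, as one checks on powers of $T$. So $Zw$ solves \eqref{lin} whenever $\Box w=0$, and in that case
\[
 (Zw)[-1]=\begin{pmatrix}\Delta+3&3\\3\Delta+6&\Delta+6\end{pmatrix}w[-1].
\]
The determinant of this matrix is $\Delta^2$. Given $f\in\cH$, choose $g\in H^5\times H^4(\RR^3)$, bounded and linear in $f$, with $\Delta^2g=f$ on $\BB$. To do so, extend $f$, convolve with a fundamental solution and cut off. The free wave $w$ with data
\[
 w[-1]=\big((\Delta+6)g_1-3g_2,\ -(3\Delta+6)g_1+(\Delta+3)g_2\big)\in H^3\times H^2
\]
then satisfies $(Zw)[-1]=f$ on $\BB$.

\medskip
\textbf{Step 2. Expansion at the vertex.}
We have $\partial^3w\in L^\infty L^2$ and $\partial^2w\in L^\infty L^6$. By Morrey's inequality, $\partial w$ is H\"older continuous of order $\frac12$ in $X$. Comparison with spatial averages gives the same in $T$. Let $\tilde w$ be $w$ minus its Taylor polynomial of degree one at $z=0$. Then
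\[
 \|\partial^j\tilde w(T)\|_{L^2(B_{|T|})}\lesssim|T|^{3-j}\|f\|,\qquad0\le j\le3,
\]
and hence $\|Z\tilde w\|_T\lesssim|T|^{1/2}\|f\|$. For smooth $w$ this norm is $O(|T|)$, so by density it is always $o(|T|^{1/2})$. Since $Z$ maps $1,X^j,T$ to $3T^{-2},3X^jT^{-2},0$, we obtain
\[
 \bS_0(\tau)f=e^\tau\bQ f+\bP f+O(e^{-\tau/2}\|f\|),\qquad \bQ f:=3w(0)\mathbf q,\quad\bP f:=3\sum_j\partial_jw(0)\mathbf p_j ,
\]
and the remainder is $o(e^{-\tau/2})$ for each $f$. The coefficients of such an expansion are unique. Applying it to $\mathbf q$, $\mathbf p_j$ and $\bS_0(\sigma)f$ gives the stated algebraic relations, with $\wP:=\bI-\bQ-\bP$.

\medskip
\textbf{Step 3. The lower bound.}
For $\frac52<\mu<3$ let $w=R^{-1}\big((R-T)^\mu-(-T-R)^\mu\big)$ in the cone. Then $Zw$ has data in $\cH$ and is homogeneous of degree $\mu-3$. It is nonzero, since its most singular term at $R=-T$ is a multiple of $(-T-R)^{\mu-2}$. So $e^{-(\mu-2)\tau}$ is an eigenvalue of $\bS_0(\tau)|_{\cH_s}$. Now let $\mu\to\frac52$.
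\end{proof}

\section{The nonlinear equation near the selfsimilar solutions}\label{sec:local}

\subsection{The local hypersurface}

\begin{proposition}\label{local}
There are a neighborhood $\cU$ of $\Psi_0$ and an analytic function $F\colon\cU\to\RR$ with $dF(f)\mathbf q\ne0$ for $f\in\cU$, such that $\cD$, $\cM$ and $\cB$ are given in $\cU$ by $F<0$, $F=0$ and $F>0$. In particular $\cN\cap\cU\subseteq\cM$. For $f\in\cM\cap\cU$ we have $\|\Psi(\tau)-\Psi_{a(f)}\|\le e^{-\tau/3}$, where $a(f)$ is continuous in $f$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Construction of $F$.}
Write $\Psi=\Psi_a+\Phi$ with \emph{constant} $a$, and let $\phi$ be the first component of $\Phi$. Then $\Phi$ has to solve the equation linearized at $\Psi_0$, with source
\[
 \bR(a,\Phi):=\big(0,\ 3(\psi_a^2-2)\phi+3\psi_a\phi^2+\phi^3\big).
\]
Let $\cX_\kappa$ be the space of continuous $\Phi\colon[0,\infty)\to\cH$ with finite norm $\sup_\tau e^{\kappa\tau}\|\Phi(\tau)\|$. For $g\in\cH_s$ consider
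\begin{equation}\label{LP}
 \Phi(\tau)=\bS_0(\tau)g+\int_0^\tau\bS_0(\tau-\sigma)\wP\bR(a,\Phi(\sigma))\,d\sigma-\int_\tau^\infty(\bP+e^{\tau-\sigma}\bQ)\bR(a,\Phi(\sigma))\,d\sigma .
\end{equation}
By Proposition~\ref{linear} and $H^1\subseteq L^6$, the right side is an analytic map $\RR^3\times\cH_s\times\cX_{1/3}\to\cX_{1/3}$. Its derivative in $\Phi$ vanishes at the origin. The implicit function theorem gives a unique small solution $\Phi_{a,g}$ for small $(a,g)$. It is analytic in $(a,g)$, and $\Phi_{a,0}=0$. Thus
\[
 \iota(a,g):=\Psi_a+\Phi_{a,g}(0)\in\cM .
\]
The derivative of $\iota$ at the origin is $(a,g)\mapsto\sqrt2\sum_ja^j\mathbf p_j+g$, an isomorphism onto $\ker\bQ$. So the image of $\iota$ is locally an analytic graph over $\Psi_0+\ker\bQ$, on which $(a,g)$ are coordinates. We write this graph as $\{F=0\}$, with $F$ analytic and $dF(\Psi_0)\mathbf q=1$.

\medskip
\textbf{Step 2. The two sides.}
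Extend $f-\Psi_0$ to $\RR^3$ by a bounded linear operator and add the constant $\Psi_0$. This defines $h$ and $f^{se_0}$. Since $\Psi_0^{se_0}=\sqrt2\,(1+s,(1+s)^2)$, we have $F(\Psi_0^{se_0})=\sqrt2s+O(s^2)$. Fix a small $\eps>0$. For $f$ near $\Psi_0$, the function $s\mapsto F(f^{se_0})$ is continuous on $[-\eps,\eps]$, negative at $-\eps$ and positive at $\eps$.

At any zero $s$ we have $f^{se_0}\in\cM\subseteq\cN$, which forces $s=h(0)$. So $h(0)$ is the only zero, and $F(f)$ has the sign of $-h(0)$. If $h(0)>0$ then $f\in\cD$, and if $h(0)<0$ then $f\in\cB$.
\end{proof}

\subsection{The manifold $\cM$: Proof of Theorem~\ref{main}(ii) and (iv)}\label{ssec:M}

\begin{proof}
Let $f\in\cM$. Changing the sign if necessary, assume that $\Psi(\tau)\to\Psi_a$. Choose $\Lambda$ with $u_a\circ\Lambda=u_0$. If $\mu$ is small and $L=\mu\Lambda$, then $\bU_Lf\in\cU$. By Lemma~\ref{slice}, the function $F\circ\bU_L$ has the properties required in (ii).

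The solution with data $\bU_Lf$ converges to $\Psi_0$, so $\bU_Lf=\iota(0,g)$ for some $g$. Since $\bR(0,\cdot)$ vanishes quadratically, the source in \eqref{LP} is $O(e^{-2\sigma/3})$. Proposition~\ref{linear} and dominated convergence give $e^{\tau/2}\Phi_{0,g}(\tau)\to0$. We return to the original frame by a map $\bU_{\mu'\Lambda^{-1}}$, which is Lipschitz near $\Psi_0$. This yields $\|\Psi(\tau)-\Psi_a\|=o(e^{-\tau/2})$, the first estimate in (iv). Consequently
\[
 \|v-v_a\|_{L^4(D^+(\Sigma_T))}^4=\int_{-\log|T|}^\infty\|\psi(\sigma)-\psi_a\|_{L^4(\BB)}^4\,d\sigma=o(T^2).
\]
The cylinder $(t,2t)\times B_{(1-\delta)t}$ lies in $D^+(\Sigma_T)$ for $T=-1/(\delta t)$, which gives the second estimate.

It remains to prove optimality. For $a=0$ the source is at least quadratic, so \eqref{LP} can also be solved in $\cX_{1/2}$. On every sufficiently small ball $V\subseteq\cH_s$ about $0$ we then have
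\[
 \|\Phi_{0,g}-\Phi_{0,g'}-\bS_0(\cdot)(g-g')\|_{\cX_{1/2}}\le\tfrac12\|g-g'\| .
\]
Suppose that $e^{\tau/2}\|\Phi_{0,g}(\tau)\|=O(\eta(-e^{-\tau}))$ for every $g\in V$. By Baire's theorem there are $k\in\mathbb N$ and a ball in $V$ on which $e^{\tau/2}\|\Phi_{0,g}(\tau)\|\le k\eta(-e^{-\tau})$ for all $\tau\ge k$. Then $\limsup_{\tau\to\infty} e^{\tau/2}\|\bS_0(\tau)|_{\cH_s}\|\le\frac12$, contrary to Proposition~\ref{linear}.
\end{proof}

\section{The blowup surface}\label{sec:surface}

\subsection{Absence of null segments: Proof of Theorem~\ref{blowup}(i)}

\begin{proof}
We have to show that $C(q)\setminus\{q\}\subseteq\Omega$ for every $q\in\Gamma$. After a translation and a scaling, $q=0$. The cones $C(-\eps e_0)$ with $\eps>0$ lie in $\Omega$. Suppose that the claim fails, and let $T_*\in(-1,0)$ be the smallest time of a point in $C(0)\setminus\Omega$.

Let $0<\delta\le\frac12\min(|T_*|,1+T_*)$, to be fixed below. Put $T_1=T_*-\delta$ and $I=[T_1,T_*+\delta]$. For $0<\eps<\delta/2$ let $u_\eps(T,X)=u(T-\eps,X)$. This is a solution on $C(0)\cap\{T\ge T_1\}$. Since $T_1<T_*$, the data $u_\eps[T_1]$ are bounded in $H^1\times L^2(B_{|T_1|})$. All constants below are independent of $\eps$.

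\medskip
\textbf{Step 1. Bounds in $L^2$.}
Let $y(T,R,\omega)=Ru_\eps(T,R\omega)$. By \eqref{total}, the flux of $u_\eps$ through the cones with vertices $se_0$, $T_1<s\le0$, is at most some $M\ge1$ which is also independent of $\delta$. For $T\in I$, $0<R\le|T|$ and $R'=R+T-T_1$, the Cauchy--Schwarz inequality along incoming rays gives
\begin{equation}\label{ray}
 \|y(T,R,\cdot)-y(T_1,R',\cdot)\|_{L^2(\Sp^2)}^2\le M\log(R'/R).
\end{equation}
Write $Y(T)=y(T,|T|,\cdot)$ for the trace on the mantle. Integrating \eqref{ray} in $R$, and also taking $R=|T|$, we see that
\[
 m(T):=\tfrac12\int_{B_{|T|}}u_\eps^2\,dX\qquad\text{and}\qquad b(T):=\tfrac12\int_{\Sp^2}Y(T)^2\,d\omega
\]
are bounded on $I$. Moreover, $\|Y(T)-Y(T_1)\|_{L^2}^2\le4M\delta/|T_*|$.

\medskip
\textbf{Step 2. An upper bound for the energy.}
By the trace theorem, $Y(T_1)$ is bounded in $L^4(\Sp^2)$. Since $(|Y|-A)_+\le Y^2/A$, there is a constant $A$, depending on $\delta$, with
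\[
 \|(|Y(T)|-A)_+\|_{L^2}^2\le16M\delta/|T_*|,\qquad T\in I .
\]
We apply the two-dimensional inequality $\|g\|_{L^4}^4\lesssim\|g\|_{L^2}^2\|g\|_{H^1}^2$ to $g=(|Y|-A)_+$. If $\delta$ is fixed small enough, it gives
\[
 \tfrac14\int_{\Sp^2}Y^4\,d\omega\le\tfrac12\int_{\Sp^2}|\nabla_\omega Y|^2\,d\omega+C\qquad\text{for almost every }T\in I.
\]
The energy $W(T):=\int_{B_{|T|}}(\frac12|\partial u_\eps|^2-\frac14u_\eps^4)\,dX$ therefore satisfies
\[
 W'(T)=-\tfrac12\int_{\partial B_{|T|}}(\partial_Tu_\eps-\partial_Ru_\eps)^2-T^{-2}\int_{\Sp^2}\big(\tfrac12|\nabla_\omega Y|^2-\tfrac14Y^4\big)\,d\omega\le C .
\]
Hence $W\le C$ on $I$.

\medskip
\textbf{Step 3. A bound in $L^4$.}
The equation gives
\[
 -\Box\big(\tfrac12u_\eps^2\big)=2(\partial_Tu_\eps)^2+\tfrac12u_\eps^4-2\big(\tfrac12|\partial u_\eps|^2-\tfrac14u_\eps^4\big).
\]
Integrating over $B_{|T|}$ we find, in the sense of distributions in $T$,
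\[
 m''+2b'+\frac{2b}{|T|}\ge\tfrac12\int_{B_{|T|}}u_\eps^4\,dX-2W .
\]
Test with a nonnegative cutoff, supported in the interior of $I$ and equal to $1$ for $|T-T_*|\le\delta/2$. By Steps 1 and 2, the integral of $u^4$ over $C(-\eps e_0)\cap\{T_*-\delta/2\le T\le T_*\}$ is bounded. Letting $\eps\to0$ we obtain $u\in L^4(C(0)\cap\{T\le T_*\})$. By Lemma~\ref{cont} this truncated cone lies in $\Omega$, which contradicts the choice of $T_*$.
\end{proof}

Together with Lemma~\ref{cont}, this gives the following dictionary between the two pictures. For every $p$ with $T_p>-1$,
\begin{equation}\label{dict}
 f^p\in\cD\iff T_p<h(X_p),\qquad f^p\in\cN\iff p\in\Gamma,\qquad f^p\in\cB\iff T_p>h(X_p).
\end{equation}
By definition, $p$ is an ODE point if and only if $f^p\in\cM$.

\subsection{Density of ODE points: Proof of Theorem~\ref{blowup}(ii)}\label{ssec:dense}

\begin{proof}
Let $V\subseteq\Gamma$ be nonempty, bounded and relatively open. In Steps 1--5 we find an ODE point in $V$.

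\medskip
\textbf{Step 1. Points with small flux.}
By part (i), for each fixed $T$ the function $p\mapsto E(f^{p,T})$ is defined and continuous on $\overline\Omega\cap\{T_p>T\}$. It is nonnegative by \eqref{total}. Hence, by \eqref{mono}, the monotone limit
\[
 \Theta(q):=\lim_{T\to T_q-}E(f^{q,T})\ge0
\]
exists for $q\in\Gamma$. Let $\theta=\inf_V\Theta$. For each $n$ there are a time $T_n$ and a nonempty relatively open set $V_n\subseteq V\cap\{T>T_n\}$ on which $E(f^{q,T_n})<\theta+1/n$. Since $\Theta\ge\theta$ on $V$,
\[
 \cF(q;\{T\ge T_n\})\le1/n\qquad\text{for all }q\in V_n .
\]

Choose a closed ball, with center $X_0$, over which $\Gamma$ lies in $V_n$. By part (i), $h(X)+|X-X_0|>h(X_0)$ on its boundary. For small $\eps>0$, the function $h(X)+(\eps^2+|X-X_0|^2)^{1/2}$ therefore attains its minimum over the ball at an interior point $X_n$. Thus there is $\beta_n$ with $|\beta_n|<1$ and
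\[
 h(X)\ge h(X_n)+\beta_n\cdot(X-X_n)-o(|X-X_n|)\qquad\text{as }X\to X_n .
\]
Let $q_n=(h(X_n),X_n)$, and let $\Lambda_n$ be the boost that maps $\{T=0\}$ to $\{T=\beta_n\cdot X\}$. Put
\[
 u^n(z):=\mu_nu(q_n+\mu_n\Lambda_nz).
\]
In the new coordinates $\Gamma$ is the graph of a $1$-Lipschitz function $h_n$ with $h_n(0)=0$. Write $\cF_n$ and $\Psi^n=(\psi^n,\psi_2^n)$ for the objects associated with $u^n$, and let $Q_n=\{|z|<n\}$. We use \eqref{total} and the invariance of the flux. If $\mu_n$ is small enough, then, with $M$ independent of $n$:
\begin{enumerate}
\item[(a)] $h_n\ge-1/n$ on $B_n$;
\item[(b)] $\cF_n(p;Q_n)\le M$ for all $p\in Q_n$ below the graph of $h_n$;
\item[(c)] $\cF_n(q;Q_n)\le1/n$ for all $q\in Q_n$ on the graph of $h_n$.
\end{enumerate}
Moreover, $\Psi^n(\tau)\in\cN$ for all $\tau\ge0$, by \eqref{dict} and Lemma~\ref{slice}. We pass to subsequences without comment. Then $h_n\to h_\infty\ge0$ locally uniformly. Let $\Omega_\infty=\{T<h_\infty(X)\}$.

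\medskip
\textbf{Step 2. Compactness.}
We average (b) over the vertex. (The vertex is also varied in \cite{MZ05}, to turn the boundary dissipation into an interior estimate.) Let $A$ be compact, and suppose that
\[
 A_r:=\{z+s\ell:\ z\in A,\ 0\le s\le r,\ \omega\in\Sp^2\}\subseteq\Omega_\infty .
\]
For large $n$, the substitution $p=z+s\ell$ gives
\[
 \int_A\int_{\Sp^2}\int_0^r|u^n(z)-s\,\ell\cdot\partial u^n(z)|^2\,s\,ds\,d\omega\,dz\le\int_{A_r}\cF_n(p;A)\,dp\le M|A_r| .
\]
The two inner integrals form a positive definite quadratic form in $(u^n(z),\partial u^n(z))$. By scaling,
\begin{equation}\label{average}
 \int_A\big(r^{-2}|u^n|^2+|\partial u^n|^2\big)\,dz\lesssim Mr^{-4}|A_r| .
\end{equation}

Let $p\in\Omega_\infty$ with $T_p>-1$. On $J(p)\cap\{T\ge-2\}$, the sequence $u^n$ is bounded in the spacetime $H^1$-norm, and hence in $L^4$. For each $n$, some slice with $T\in[-2,-1]$ carries bounded data. A rescaled Lemma~\ref{cont} shows that $u^n[T]$ is bounded in $H^1\times L^2$ on all cross-sections of $C(p)$, and that $u^n$ is bounded in $L^6(C(p))$.

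So $u^n$ converges to some $u^\infty$, weakly in $H^1(C(p))$ and strongly in $L^4(C(p))$, for all such $p$. The data at $T=-1$ converge weakly in $H^1_{\rm loc}\times L^2_{\rm loc}(\RR^3)$. Passing to the limit in the integral equation, we see that $u^\infty$ is a solution whose blowup function $\tilde h$ satisfies $\tilde h\ge h_\infty$.

\medskip
\textbf{Step 3. The limit is singular at the origin.}
Fix $\tau\ge0$. Apply \eqref{average} with $A=C(0)\cap\{e^{-\tau-1}\le|T|\le e^{-\tau}\}$ and $r=e^{-\tau-2}$. For large $n$ we find $\sigma_n\in[\tau,\tau+1]$ with $\|\Psi^n(\sigma_n)\|^2\lesssim M$. On the other hand, $\|\Psi^n\|\ge\eps_0$ at all times, because $\Psi^n$ stays outside $\cD$. By Lemma~\ref{cont} there is $\tau_1$, depending only on $M$, such that
\[
 \int_{\sigma_n}^{\sigma_n+\tau_1}\int_\BB(\psi^n)^4\,d\xi\,d\sigma\ge1 .
\]
In the limit, $\int_\tau^{\tau+\tau_1+1}\int_\BB(\psi^\infty)^4\ge1$ for every $\tau\ge0$. Hence $u^\infty\notin L^4(C(0))$, and $\tilde h(0)=0$.

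Now apply part (i) to $u^\infty$. It gives $\rho>0$ with $h_\infty\le\tilde h\le1-4\rho$ on $\Sp^2$. Let
\[
 O:=\{z:|z|<\rho,\ T<0\}.
\]
For large $n$, all $z\in O$ and all $\omega\in\Sp^2$, we have $h_n(X+\omega)<T+1$. Thus every future null ray from $O$ reaches the graph of $h_n$. The parameter $\lambda_n(z,\omega)$ for which $z+\lambda_n\ell$ lies on the graph is unique by part (i), and $|T|-1/n\le\lambda_n\le1$.

Let $\lambda(z,\omega)\in[|T|,1]$ be the first such parameter for $h_\infty$. Then $\lambda(z+s\ell,\omega)=\lambda(z,\omega)-s$. Also $\lambda_n\to\lambda$ almost everywhere on $O\times\Sp^2$. Indeed, for fixed $X$ and $\omega$ the nondecreasing functions $s\mapsto s-h_n(X+s\omega)$ converge, and for all but countably many $T$ their limit takes the value $-T$ only once.

\medskip
\textbf{Step 4. An equation along null rays.}
Fix $\omega$. The Lipschitz map $(Y,r)\mapsto(h_n(Y),Y)-r\ell$ has Jacobian $1-\omega\cdot\nabla h_n(Y)\in[0,2]$. It sends $(X+\lambda_n\omega,\lambda_n)$ to $z$. For compact $A\subseteq O$, the area formula and (c) give
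\[
 \int_{\Sp^2}\int_A\lambda_n\,|u^n-\lambda_n\,\ell\cdot\partial u^n|^2\,dz\,d\omega\le2\int_{B_2}\cF_n\big((h_n(Y),Y);A\big)\,dY\le\frac{2|B_2|}n .
\]
(The first inequality is proved for the smooth approximations of Section~\ref{ssec:dev}, with $h_n$ fixed, and passes to the limit.) It follows that $\ell\cdot\partial u^n\to u^\infty/\lambda$ in $L^2(A\times\Sp^2)$. Since $\int_{\Sp^2}|\ell\cdot\zeta|^2d\omega\simeq|\zeta|^2$ for $\zeta\in\RR^4$, we conclude that
\begin{equation}\label{strong}
 u^n\to u^\infty\ \text{ strongly in }H^1_{\rm loc}(O),\qquad \ell\cdot\partial u^\infty=u^\infty/\lambda\ \text{ a.e.\ on }O\times\Sp^2 .
\end{equation}

\medskip
\textbf{Step 5. Rigidity.}
By \eqref{strong}, $|\partial u^\infty|\lesssim|u^\infty|/|T|$ on $O$. The functions $\log(|u^\infty|^2+\eps)$ are therefore locally Lipschitz, uniformly in $\eps>0$. The set $O$ is connected and $u^\infty\not\equiv0$ there by Step 3. So $|u^\infty|$ is locally bounded above and below, and $g:=1/u^\infty$ is locally Lipschitz and of one sign.

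We have $\ell\cdot\partial g=-g/\lambda$ and $\ell\cdot\partial\lambda=-1$. Thus $g/\lambda$ is constant along almost every null line, and $(\ell\cdot\partial)^2g=0$ in distributions for all $\omega$. A symmetric tensor that vanishes on all null vectors is a multiple of the Minkowski metric $\mathsf m$. Hence $\partial_\mu\partial_\nu g=c\,\mathsf m_{\mu\nu}$ for a distribution $c$. For $\kappa\ne\mu$ we get $\mathsf m_{\mu\mu}\partial_\kappa c=\partial_\mu(\partial_\kappa\partial_\mu g)=0$, without summation. So $c$ is constant, and $g$ is a polynomial of degree at most two.

Since $u^\infty$ is unbounded near the origin, $g(0)=0$. Since $g$ has one sign on $O$, also $\nabla_Xg(0)=0$. In terms of $g$ the wave equation reads
\[
 2\big((\partial_Tg)^2-|\nabla_Xg|^2\big)=1-g\,\Box g .
\]
It follows that $\pm g=-T/\sqrt2+O(|z|^2)$, and therefore $\Psi^\infty(\tau)\to\pm\Psi_0$ in $\cH$.

For large $\tau$, \eqref{strong} gives $\Psi^n\to\Psi^\infty$ in $L^2([\tau,\tau+1],\cH)$. So there are $n$ and $\sigma$ with $\pm\Psi^n(\sigma)\in\cU\cap\cN$. Proposition~\ref{local} shows that $\Psi^n(\sigma)\in\cM$. By Lemma~\ref{slice}, $q_n\in V$ is an ODE point.

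\medskip
\textbf{Step 6. Openness and regularity.}
By Theorem~\ref{main}(ii), $\cM$ is open in $\cN$. Since $q\mapsto f^q$ maps $\Gamma$ continuously into $\cN$, the ODE points form an open set.

Let $q$ be one of them. Change the frame and the sign, and restart from a later slice, so that $f^{q'}\in\cU$ for all $q'\in\Gamma$ near $q$. Write $a=a(f^q)$. Let $q'\to q$ in $\Gamma$, with $d=|q'-q|$ and $(q'-q)/d\to\zeta$. By the uniform estimate in Proposition~\ref{local}, the functions $d\,u(q+dz)$ converge in $L^2_{\rm loc}$ to $u_a(z)$ inside $J(0)$, and to $u_a(z-\zeta)$ inside $J(\zeta)$. These cones overlap, so $\zeta$ lies in the plane $\langle a\rangle T+a\cdot X=0$. Thus $h$ is differentiable at $X_q$, with gradient $-a/\langle a\rangle$. The same holds at nearby points, and $a(f^{q'})$ is continuous.
\end{proof}

\section{The threshold}\label{sec:threshold}

\subsection{General data: Proof of Theorem~\ref{main}(i) and (iii)}\label{ssec:general}

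\begin{proof}
We extend data from $\BB$ to $\RR^3$ by a fixed bounded linear operator which preserves radial symmetry.

\medskip
\textbf{Step 1. The common boundary.}
We know that $\cD$ is open. Let $f\in\cB$. By \eqref{dict}, $h(0)<0$, so Theorem~\ref{blowup} provides an ODE point $q$ in the interior of $C(0)$. For small $\eps>0$, the point $p=q+\eps e_0$ is still interior to $C(0)$, and $f^p\in\cB$ is close to $f^q\in\cM$. By Theorem~\ref{main}(ii), $f^p$ is an interior point of $\cB$. For $g$ near $f$ we get $g^p\in\cB$, and hence $g\in\cB$. So $\cB$ is open.

It follows that $\partial\cD$ and $\partial\cB$ are contained in $\cN$. Conversely, let $f\in\cN$. Then $f^{se_0}\to f$ as $s\to0$. By \eqref{dict}, these data lie in $\cD$ for $s<0$ and in $\cB$ for $s>0$. This proves (i).

\medskip
\textbf{Step 2. Density.}
If $f\in\cN$, then $0\in\Gamma$. By Theorem~\ref{blowup} there are ODE points $q_n\to0$. Then $f^{q_n}\in\cM$ and $f^{q_n}\to f$. Thus $\cM$ is dense in $\cN$. By (ii) it is also open in $\cN$, so $\cE:=\cN\setminus\cM$ is closed.

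\medskip
\textbf{Step 3. Curves.}
The curves avoiding $\cE$ form an open set. Their density follows from the following claim. \emph{For $f\in\cH$ and $\eta>0$ there is a ball $V$ about $f$ such that any two points of $V\setminus\cE$ can be joined outside $\cE$ within distance $\eta$ of $f$.} Indeed, one subdivides a given curve finely, moves the nodes off the nowhere dense set $\cE$, and joins them again.

For the claim we may assume $f\in\cE$. Choose $\eps>0$ and then $V$ so that, for all $g\in V$,
\[
 \|g^{se_0}-f\|<\eta\ \text{ for }|s|\le\eps,\qquad g^{-\eps e_0}\in\cD,\qquad g^{\eps e_0}\in\cB .
\]
If $g\in V\cap\cD$, the path $g^{se_0}$, $-\eps\le s\le0$, lies in $\cD$. It joins $g$ to the convex set $\{\tilde g^{-\eps e_0}:\tilde g\in V\}\subseteq\cD$. So all points of $V\cap\cD$ can be joined to each other, and likewise those of $V\cap\cB$. The set $V\cap\cM$ is nonempty by Step 2. Each of its points is the center of a ball in $V\setminus\cE$ which meets both $\cD$ and $\cB$. This proves the claim.
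\end{proof}

\subsection{Radial data: Proof of Theorem~\ref{radial}}

\begin{proof}
Let $f\in\cN\cap\Hr$. We write $\rho=|\xi|$ and $y=Ru=\rho\psi$.

\medskip
\textbf{Step 1. The orbit is precompact.}
By \eqref{total}, the flux is bounded for all vertices in the interior of $C(0)$ with $T_p\ge-\frac12$. For $\tau\ge2$, rescale the cone $J(-\frac12e^{-\tau}e_0)\cap\{T\ge-2e^{-\tau}\}$ to unit size and argue as in Step 2 of Section~\ref{ssec:dense}. This shows that $\psi(\tau)$ is bounded in $H^1(B_{1/2})$. In particular, $y$ is bounded on $\{\rho=\frac12\}$.

From a point with $\frac12<\rho<1$, follow the incoming ray until it reaches $\rho=\frac12$. As in \eqref{ray}, we get $|y|\lesssim1+|\log(1-\rho)|^{1/2}$. Hence $\psi(\tau)$ is bounded in $L^6(\BB)$, and by \eqref{duhamel}, $\Psi(\tau)$ is bounded in $\cH$.

By \eqref{energy}, on each cylinder $[0,\tau_1]\times\BB$ the time translates of $\psi$ are bounded in $H^1$ and in $L^4L^{12}$. They are therefore precompact in $L^3L^6$. By \eqref{duhamel}, the set of all $\Psi(\tau+\tau_1)$, $\tau\geq0$, lies within $O(e^{-\tau_1/2})$ of a compact set. As $\tau_1$ is arbitrary, the orbit is precompact.

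\medskip
\textbf{Step 2. Limit points are static.}
The set of limit points of $\Psi(\tau)$ is compact and connected. By \eqref{mono}, each limit point lies on a bounded solution, defined for all $\tau\in\RR$, along which $E$ is constant. For such a solution $y$ equals a constant $c$ on the light cone. By radial Sobolev embedding, $y$ is bounded and $|y-c|\lesssim(1-\rho)^{1/2}$.

In the null coordinates $\alpha=-T-R$, $\beta=-T+R$ the equation is $y_{\alpha\beta}=y^3/(\beta-\alpha)^2$. Integration over rectangles gives
\[
 y(\alpha,\beta)=c-\int_0^\alpha\int_\beta^\infty\frac{y(\alpha',\beta')^3}{(\beta'-\alpha')^2}\,d\beta'\,d\alpha',\qquad0\le\alpha<\beta .
\]
For $\mu>0$, the function $y(\mu\alpha,\mu\beta)$ solves the same integral equation. Let $d(\kappa)$ be the supremum of $|y(\alpha,\beta)-y(\mu\alpha,\mu\beta)|$ over $\{\alpha/\beta=\kappa\}$. The substitution $\kappa'=\alpha'/\beta'$ yields
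\[
 d(\kappa)\lesssim\int_0^\kappa\frac{\log(1/\kappa')}{(1-\kappa')^2}\,d(\kappa')\,d\kappa',\qquad0<\kappa<1 .
\]
By Gronwall's inequality $d=0$. So $y$ depends on $\rho$ only.

\medskip
\textbf{Step 3. Convergence.}
Following \cite{BBMW}, we use the hyperbolic radius $r$, where $\rho=\tanh r$. A static solution $y=Y(r)$ satisfies
\[
 Y''+\frac{Y^3}{\sinh^2r}=0 .
\]
For data in $\Hr$, the function $Y$ is bounded and $|Y|\lesssim r^{1/2}$. The equation then shows that $Y(0)=0$, that $b=Y'(0)$ exists, and that $Y'=O(e^{-2r})$.

For every $b\in\RR$, the solution with $Y(0)=0$ and $Y'(0)=b$ is determined by the Volterra equation
\[
 \frac{Y(r)}r=b-\int_0^r\Big(1-\frac sr\Big)\Big(\frac{Y(s)}s\Big)^3\frac{s^3}{\sinh^2s}\,ds .
\]
It is global with $|Y'|\le|b|$, because $\frac12Y'^2+\frac14Y^4/\sinh^2r$ is nonincreasing. The kernel is integrable, so $Y/r\in L^\infty$ depends analytically on $b$. Hence $Y'(\infty)=b+O(b^3)$ is a nonzero analytic function of $b$, and there are only countably many static solutions in $\Hr$. The connected limit set is thus a single point $\Psi_*$. It is not $0$, since $f\notin\cD$. This proves (i).

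\medskip
\textbf{Step 4. The other profiles have two unstable directions.}
Let $\Psi_*\ne0,\pm\Psi_0$ be a static radial solution, and let $Y$ be as above. The instability of such profiles was found in \cite{BBMW}. We include a short proof of what we need.

Consider $H=-\partial_r^2-3Y^2/\sinh^2r$ on $L^2(0,\infty)$ with a Dirichlet condition. Its potential is bounded and $O(e^{-2r})$. If $\chi$ is an eigenfunction with eigenvalue $-\nu^2$, $\nu>0$, then $R^{-1}(T^2-R^2)^{-\nu/2}\chi(r)$ solves the equation linearized at $\Psi_*$. In similarity coordinates it grows like $e^{\nu\tau}$. Its data lie in $\Hr$, because $\partial_r(\chi\cosh^\nu r)=O(e^{-2r})$.

Translations in time and space lead to the functions
\[
 \chi_0=Y'\sinh r,\qquad\chi_1=Y'\cosh r-\frac Y{\sinh r}.
\]
Both vanish at $0$ and are $O(e^{-r})$. Differentiation shows that $H\chi_0=-\chi_0$ and $(H+2\sinh^{-2}r)\chi_1=-\chi_1$. Neither vanishes identically, since $Y$ is not a multiple of $\tanh r$. So $-1$ is an eigenvalue of $H$, and $\langle H\chi_1,\chi_1\rangle<-\|\chi_1\|_{L^2}^2$ shows that there is a smaller one.

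\medskip
\textbf{Step 5. Density in the radial class.}
The proofs of Theorem~\ref{main}(i) and (ii) apply in $\Hr$, where $a=0$ and no boost is needed. Step 3 of Section~\ref{ssec:general} also applies once density is known. For the rest of this step all sets are taken in $\Hr$.

Let $\bU$ be the time-one map and $\bA$ its derivative at a point $\Psi_*$ as in Step 4. The operator $g\mapsto(0,3\psi_*^2g_1)$ is compact, and hence so is $\bA-\bS(1)$. The essential spectral radius of $\bA$ is therefore at most $e^{-1/2}$. Splitting off the spectrum outside the closed unit disc gives $\Hr=\cH_+\oplus\cH_-$ with $2\le\dim\cH_+<\infty$. In a suitable equivalent norm,
\[
 \|\bA g_+\|\ge\nu_+\|g_+\|,\qquad\|\bA g_-\|\le\nu_-\|g_-\|,\qquad1<\nu_-<\nu_+ .
\]
Choose a closed ball about $\Psi_*$ on which $\bU-\bA$ has a small Lipschitz constant. Let $\cW$ be the closed set of points whose forward orbit stays in this ball. If the difference $g$ of two points of $\cW$ satisfies $\|g_-\|\le\|g_+\|$, then this inequality persists under iteration and $\|g_+\|$ grows geometrically, so $g=0$. Thus $\cW$ meets each translate of $\cH_+$ at most once.

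We claim that $\cW\cap\cN$ is nowhere dense in $\cN$. Otherwise some product of open balls $V_+\times V_-$ meets $\cN$, and does so only inside $\cW$. Each set $(V_+\times\{g_-\})\setminus\cN$ is then a ball of dimension at least two with at most one point removed. It is connected, so it lies in $\cD$ or in $\cB$. Both alternatives are open conditions on $g_-\in V_-$, so only one of them occurs. This contradicts $\cN=\partial\cD=\partial\cB$.

By Lemma~\ref{slice}, $\bU^k$ restricts to a continuous open map $\cN\to\cN$. So each set $\bU^{-k}(\cW)\cap\cN$ is closed and nowhere dense in $\cN$. By Step 3, countably many sets of this form cover $\cN\setminus\cM$. Baire's theorem shows that $\cM$ is dense in $\cN$, which proves (ii).

\medskip
\textbf{Step 6. The rate for regular data.}
Let $\cH^4$ be the space of radial data in $H^4(\BB)\times H^3(\BB)$. For such data, the wave $w$ in the proof of Proposition~\ref{linear} can be taken radial with data in $H^6\times H^5$, so $w\in C^4$. Its Taylor polynomial of degree three is a combination of $1$, $T$, $3T^2+R^2$ and $T^3+TR^2$. The operator $Z$ maps these to $3T^{-2}$, $0$, $3(R^2/T^2-1)$ and $0$. The remainder satisfies $\|\partial^j\tilde w(T)\|_{L^2(B_{|T|})}\lesssim|T|^{11/2-j}$ for $j\le6$. Hence, on $\cH^4$,
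\[
 \bS_0(\tau)=e^\tau\bQ+e^{-\tau}\bQ'+O(e^{-3\tau}),
\]
where $\bQ'$ projects onto the data $\mathbf r$ of the solution $1-R^2/T^2$. Suppose that a bounded solution of the linearized equation has a source of size $O(e^{-\kappa\tau})$ in $\cH^4$, with $\kappa>0$ and $\kappa\ne1,3$. By Duhamel's formula it then has the form
\begin{equation}\label{expand}
 ce^{-\tau}\mathbf r+O(e^{-\min(\kappa,3)\tau}).
\end{equation}

Now let $f\in\cM\cap\cH^4$, say with limit $\Psi_0$, and let $\Phi=\Psi-\Psi_0$. We know that $\|\Phi(\tau)\|\lesssim e^{-\tau/2}$. The estimate $\|\phi^k\|_{H^3}\lesssim\|\phi\|_{H^1}^{k-1}\|\phi\|_{H^4}$, $k=2,3$, shows that regularity persists and that $\|\bR(0,\Phi)\|_{\cH^4}\lesssim e^{-\tau/2}\|\Phi\|_{\cH^4}$. Also $\|\bQ\Phi\|_{\cH^4}\lesssim\|\Phi\|$. Duhamel's formula for $(\bI-\bQ)\Phi$ and Gronwall's inequality give $\|\Phi\|_{\cH^4}\lesssim e^{-\tau/2}$. Applying \eqref{expand} with $\kappa=\frac9{10}$ and then with $\kappa=\frac95$, we find $\Phi=ce^{-\tau}\mathbf r+O(e^{-9\tau/5})$.

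The solution $\sqrt2/(t+b)$ corresponds to $\psi=\sqrt2/(1+be^{-\tau}(1-\rho^2))$. It is smooth for large $\tau$, and it has the same expansion if $b=-c/\sqrt2$. The difference of the two solutions is $O(e^{-9\tau/5})$. It solves the linearized equation with a source bounded by $Ce^{-\tau}$ times its own norm. Two more applications of \eqref{expand}, with $\kappa=\frac{14}5$ and $\kappa=\frac{19}5$, show that it is $O(e^{-3\tau})$. Since $\psi=tv$ and $e^\tau=t(1-\rho^2)$, this proves (iii).
\end{proof}

\subsection{Data on a flat slice: Proof of Corollary~\ref{cauchy}}

\begin{proof}
The Penrose transform maps $\{t\ge0\}$ onto the part of $[0,\infty)\times\Sp^3$ inside the open backward cone of timelike infinity $i^+$. It turns \eqref{cwe} into
\[
 \partial_s^2U-\Delta_{\Sp^3}U+U=U^3,
\]
preserves the $L^4$-norm, and identifies $\cH_c$ with $H^1\times L^2(\Sp^3)$. The construction of the maximal development in Section~\ref{ssec:dev} uses only energy estimates, so it applies on the cylinder. The Kelvin coordinates extend to a conformal chart in which the closure of $D^+(\Sigma_{-1})$ is $C(0)$ and $i^+$ is the origin.

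Suppose that $v$ exists on all of $\{t\ge0\}$. We claim that the development of $U$ contains every point $p\neq i^+$ of the closed backward cone of $i^+$ with $s\geq0$. If not, take an exceptional point $p$ with the smallest $s$. The null segment from $p$ to $i^+$ lies in the blowup surface, while the backward cone of $p$, without $p$, lies in the development. In a conformal chart about $p$, choose a flat disc in the development which is slightly larger than a cross-section of this cone. Extend the data from the disc to its hyperplane. The resulting blowup surface agrees with that of $U$ near $p$ and contains a null segment. This contradicts Theorem~\ref{blowup}(i).

So all data with a global solution lie in the open set $\mathcal O\subseteq\cH_c$ of data for which $U$ exists on the causal past of $\overline{\Sigma_{-1}}$. Let $\Pi\colon\mathcal O\to\cH$ assign the induced data on $\Sigma_{-1}$. As in Lemma~\ref{slice}, $\Pi$ is analytic. Its derivative is surjective: extend linearized data from $\overline{\Sigma_{-1}}$ to a spacelike Cauchy surface of the cylinder, and solve backwards with the potential cut off to the past of $\overline{\Sigma_{-1}}$. The same holds for radial data.

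The sets $\cD,\cN,\cM$ and $\cB\cap\mathcal O$ in $\cH_c$ are the preimages under $\Pi$ of their counterparts in $\cH$. The whole set $\cB\subseteq\cH_c$ is open as well. Indeed, if $v$ is not global, then by \eqref{dict} its rescaled data on some ball lie in the open set $\cB\subseteq\cH$.

In suitable local analytic coordinates $\Pi$ is a linear projection, so the stated parts of Theorems~\ref{main} and \ref{radial} pull back to $\cH_c$. Data in $C_c^\infty$ are smooth on $\Sp^3$, and by persistence of regularity they induce smooth data on $\overline{\Sigma_{-1}}$. Finally, arbitrarily near any point of $\cM$ there are $C_c^\infty$ data on both sides of $\cM$, radial if that point is radial. The segment joining them meets $\cM$.
\end{proof}

\end{document}
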